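\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prp}[lma]{Proposition}
\theoremstyle{definition}
\newtheorem{pgr}[lma]{}
\newtheorem{rmks}[lma]{Remarks}
\newtheorem{qst}[lma]{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\ca}{$C^*$-algebra}
\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}
\DeclareMathOperator{\rr}{rr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\locdim}{locdim}

\title{Generators in $C^*$-algebras of finite nuclear dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary 46L05; Secondary 46L85}

\begin{document}

\begin{abstract}
We prove a noncommutative Menger--N\"obeling theorem: a separable \ca{} of nuclear dimension $n\geq1$ is generated by a generic tuple of $2n+1$ self-adjoint elements. This number is optimal, and it drops to $n+1$ if the algebra has no characters.

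It follows that a separable \ca{} of nuclear dimension one has a dense set of generators if and only if its space of characters is totally disconnected. We also show that the real rank of a \ca{} never exceeds its nuclear dimension.
\end{abstract}

\maketitle

\section{Introduction}

How many elements are needed to generate a separable \ca, and when does a generic tuple of that length generate? For commutative algebras, the basic answer is the Menger--N\"obeling theorem: if $X$ is a compact metric space of dimension at most $n$, then a generic map $X\to\RR^{2n+1}$ is an embedding. Thiel \cite{Thi21} turned the second question into an invariant, the \emph{generator rank}. For a unital, separable \ca{} $A$, one has $\gr(A)\leq N$ if a generic self-adjoint $(N+1)$-tuple generates $A$. Thus $\gr(A)\leq1$ says that a generic element is a generator.

Thiel computed the generator rank of subhomogeneous algebras in \cite{Thi23}. In \cite{Thi22} he posed the problem of describing the \ca{s} with a dense set of generators, and he showed that they include the separable, $\mathcal{Z}$-stable algebras of real rank zero and the classifiable simple algebras. Density of generators has since been proved for simple tracially AF algebras \cite{BCC26}, and for unital pure algebras of real rank zero and stable rank one whose quasitraces are traces \cite{ELN26b}. The existence of one generator is known more widely, for instance for unital $\mathcal{Z}$-stable algebras \cite{TW14}, for graph algebras \cite{CGW26}, and for simple, unital, tracial algebras with strict comparison \cite{ELN26b}. On the other hand, Elliott, Li and Niu \cite{ELN26a} found a simple AH-algebra that is not singly generated.

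These positive results rest on a concrete model, on tensorial absorption, or on comparison. Here we assume only that the nuclear dimension, the noncommutative covering dimension of Winter and Zacharias \cite{WZ10}, is finite. Let $A$ be separable, let $n\geq1$ satisfy $\dimnuc(A)\leq n$, and let $X$ be the space of characters of the minimal unitization of $A$. Our main result, Theorem~\ref{thm:main}, states that
\[
\dim(X\times X)\ \leq\ \gr(A)\ \leq\ \max\{n,\dim(X\times X)\}\ \leq\ 2n.
\]
The bound $2n$ is that of Menger and N\"obeling, and only the commutative quotient can push the generator rank above $n$. For $n=1$ we obtain a complete answer to Thiel's problem: generators are dense exactly when $X$ is totally disconnected (Corollary~\ref{cor:one}). This contains the results of \cite{Thi22} on Kirchberg algebras and on classifiable algebras, and it uses neither classification nor the UCT. We also prove that $\rr(A)\leq\dimnuc(A)$ for every \ca{} (Theorem~\ref{thm:rr}). To our knowledge, it was not known whether finite nuclear dimension forces either rank to be finite, or forces a separable algebra to be finitely generated.
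\\

The proof runs as follows. To approximate an element $z$ by polynomials in a tuple, it suffices to show that projections commuting with the tuple almost commute with $z$. Nuclear dimension provides $n+1$ \emph{colors}, on each of which $A$ looks approximately finite-dimensional. On one color, we perturb one self-adjoint element so that it labels the minimal projections by distinct eigenvalues, and another so that it links them. This goes back to Olsen and Zame \cite{OZ76}, and assigning one coordinate to each color is modelled on \cite[Lemma~3.2]{Thi22}.

There are two obstacles. First, the labels also occur as eigenvalues outside the color. Without real rank zero one cannot remove them, but by Lin's theorem on almost commuting matrices one can remove each label on one prescribed color. In a matrix block of size at least $n+1$, the links then isolate the whole block (Lemma~\ref{lma:isolate}). Lin's theorem was used earlier in connection with nuclear dimension by Brake and Winter \cite{BW19}.

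Second, labels and links appear to need two coordinates per color. We cut the coordinates into blocks using the spectrum of one of them, and we use diagonal blocks as labels and off-diagonal blocks as links (Proposition~\ref{prp:corner}). Then $n+1$ coordinates suffice for the ideal that has no irreducible representations of dimension below $2n+4$. The quotient is subhomogeneous, and there we apply \cite{Thi23}.

\subsection*{Notation}

We write $A_\sa$ for the self-adjoint part of $A$, and $z\in_\varepsilon B$ for $\dist(z,B)<\varepsilon$. Ideals are closed and two-sided. A property is \emph{generic} if it holds on a dense $G_\delta$-set. We fix a free ultrafilter $\omega$ and regard $A$ as a subalgebra of its ultrapower $A_\omega$. Limits in the index $m$ are taken along $\omega$. Spectral projections are taken in the bidual, and representations are extended normally to it.

\section{The generator rank}

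We collect the known results that we use, followed by two elementary lemmas. The generator rank of $A$ equals that of its minimal unitization $\widetilde{A}$, by definition.

\begin{thm}[{\cite[Theorems~3.4, 3.13, 6.2]{Thi21}}]
\label{thm:basic}
Let $A$ be a separable \ca. Then $\gr(A)\leq N$ if and only if $\rr(A)\leq N$ and the generating tuples are dense in $A_\sa^{N+1}$. For unital $A$, the condition on the real rank can be omitted. The generator rank does not increase when passing to quotients.
\end{thm}

The generating tuples always form a $G_\delta$-set, because the condition $z\in_\varepsilon C^*(a_0,\ldots,a_N)$ is open.

\begin{thm}[{\cite[Theorem~5.5]{Thi23}}]
\label{thm:subhom}
Let $A$ be subhomogeneous, and let $X_d$ be the part of its spectrum given by the $d$-dimensional irreducible representations. Then
\[
\gr(A)=\max\Big\{\locdim(X_1\times X_1),\ \max_{d\geq2}\Big\lceil\frac{\locdim(X_d)+1}{2d-2}\Big\rceil\Big\}.
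\]
\end{thm}

For second countable, locally compact Hausdorff spaces, $\locdim$ is the covering dimension.

Let $C$ be a unital \ca{} and let $Y\subseteq C_\sa$. A \emph{reducing projection} for $Y$ is a projection $T$ on the space of a unital representation of $C$ that commutes with the image of $Y$. We suppress the representation in the notation.

\begin{lma}
\label{lma:distance}
Let $z\in C$. If $\|[T,z]\|\leq\varepsilon$ for all reducing projections $T$ for $Y$, then $\dist(z,C^*(1,Y))\leq\varepsilon$.
\end{lma}
\begin{proof}
Set $B:=C^*(1,Y)$. By the Hahn--Banach theorem, it suffices to show $|f(z)|\leq\varepsilon$ for each functional $f$ of norm one that annihilates $B$. Write $f=\langle\,\cdot\,\xi,\eta\rangle$ with unit vectors in some representation, and let $T$ be the projection onto $\overline{B\xi}$. Then $T\xi=\xi$ and $T\eta=0$, so $|f(z)|=|\langle[T,z]\xi,\eta\rangle|\leq\varepsilon$.
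\end{proof}

\begin{pgr}
\label{pgr:ideals}
For $e\in A_+$ and $r\geq1$, let $I_r(e)$ be the intersection of the kernels of all representations in which $e$ has rank at most $r$. By the Amitsur--Levitzki theorem, this is the ideal generated by the values of the standard polynomial of degree $2r$ on $\overline{eAe}$. Hence $I_r(e)$ depends only on $\overline{eAe}$, and it is the closure of the increasing union of the ideals $I_r((e-\tau)_+)$ as $\tau\downarrow0$. If $A$ is unital, then $A/I_r(1)$ is subhomogeneous.

If $g_0,\ldots,g_r\in\overline{eAe}$ are positive and pairwise orthogonal, then every product that contains all of them as factors belongs to $I_r(e)$.
\end{pgr}

\begin{pgr}
Let $\varphi\colon F\to A$ be a completely positive contractive (c.p.c.) order zero map, with $F$ unital, and set $h:=\varphi(1)$. By \cite{WZ09}, there is a \emph{supporting homomorphism} $\pi\colon F\to A^{**}$ whose image commutes with $h$, such that $\varphi(y)=h\pi(y)$ and $\pi(1)$ is the support of $h$. Moreover, $g(h)\pi(y)\in A$ for all $g\in C_0((0,1])$.
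\end{pgr}

The estimate in the next result does not depend on the size of $F$.

\begin{lma}
\label{lma:move}
Let $\varphi\colon F\to A$ be as above, and let $p^+,p^-\in F$ be projections with sum $1$. Let $u_+,u_-\in A$ be orthogonal positive contractions with $\|(1-u_\pm)\varphi(p^\pm)\|\leq\eta^2$, where $0<\eta<\frac12$. Then there is a c.p.c.\ order zero map $\varphi'\colon F\to A$ with $\|\varphi'-\varphi\|\leq7\sqrt{\eta}$ and $\varphi'(p^\pm)\in\overline{u_\pm Au_\pm}$.
\end{lma}
\begin{proof}
The contraction $U:=u_+\pi(p^+)+u_-\pi(p^-)$ satisfies $\|(1-U)h\|\leq2\eta^2$. Set $g:=(h-\eta)_+$ and $Y:=Ug\in A$. On the support of $g$, the operator $1-U$ has norm at most $2\eta$. Hence $\|Y-g\|\leq2\eta$ and $(1-2\eta)^2g^2\leq Y^*Y\leq g^2$, and therefore $(1-2\eta)g\leq|Y|\leq g$.

Let $Y=V|Y|$ be the polar decomposition. Conjugation by $V$ is then an isomorphism from $\overline{gAg}$ onto $\overline{YAY^*}$, so $\varphi'(y):=Vg\pi(y)V^*$ defines a c.p.c.\ order zero map into $A$. Since $u_+u_-=0$, the element $|Y|$ commutes with $\pi(p^\pm)$. Thus $V\pi(p^\pm)$ is the polar part of $u_\pm g\pi(p^\pm)$, which gives $\varphi'(p^\pm)\in\overline{u_\pm Au_\pm}$. Finally, $\|Vg-g\|\leq4\eta$, whence $\|Vg^{1/2}-g^{1/2}\|^2\leq8\eta$ and $\|\varphi'-\varphi\|\leq\eta+2\sqrt{8\eta}\leq 7\sqrt\eta$.
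\end{proof}

\section{Nuclear dimension and real rank}

Except in Theorem~\ref{thm:rr}, and until the end of the proof of Proposition~\ref{prp:corner}, $A$ denotes a unital, separable \ca{} with $\dimnuc(A)\leq n$.

\begin{pgr}
We use the following form of this assumption; see \cite[Proposition~3.2]{WZ10} and \cite[Proposition~2.2]{RT17}. For each \emph{color} $i\in\{0,\ldots,n\}$ there are finite-dimensional algebras $F_{i,m}$, c.p.c.\ order zero maps $\varphi_{i,m}\colon F_{i,m}\to A$, and a c.p.c.\ order zero map $\psi_i$ from $A$ to the ultraproduct $F_i:=\prod_\omega F_{i,m}$, such that
\[
a=\sum_{i=0}^n\varphi_i(\psi_i(a))\qquad\text{for all }a\in A.
\]
Here $\varphi_i\colon F_i\to A_\omega$ is the order zero map induced by the $\varphi_{i,m}$. We fix these data and set
\[
d_i:=\psi_i(1),\qquad k_i:=\varphi_i(d_i).
\]
Let $\rho_i$ be the supporting homomorphism of $\psi_i$, so that $\psi_i(a)=d_i\rho_i(a)=\rho_i(a)d_i$. When the color is fixed, we omit the index $i$.

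Lin's theorem \cite{Lin97} says that almost commuting self-adjoint contractive matrices are close to commuting self-adjoint matrices, uniformly in the dimension. Consequently, two commuting self-adjoint elements of $F_i$ lift to commuting self-adjoint elements of $\prod_mF_{i,m}$.
\end{pgr}

\begin{lma}
\label{lma:central}
The elements $k_i$ commute with $A$ and have sum $1$. For $a\in A$ and $y\in F_i$ we have
\begin{equation}
\label{eq:module}
a\varphi_i(d_iy)=\varphi_i(\psi_i(a)y).
\end{equation}
If $y=g(d_i)y$ for a continuous function $g$ that vanishes near $0$, then $\rho_i(a)y\in F_i$ and
\begin{equation}
\label{eq:module2}
a\varphi_i(y)=\varphi_i(\rho_i(a)y).
\end{equation}
\end{lma}
\begin{proof}
The completely positive map $\varphi_i\psi_i$ is dominated by the inclusion $A\to A_\omega$, which is a homomorphism. By Arveson's Radon--Nikodym theorem, $k_i$ commutes with $A$ and $\varphi_i\psi_i(a)=ak_i$. Multiplying on the right by the supporting homomorphism of $\varphi_i$, evaluated at $y$, gives \eqref{eq:module}. For \eqref{eq:module2}, write $y=d_iy'$ with $y'\in F_i$.
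\end{proof}

The next lemma says that the sign of a self-adjoint element exists on each color.

\begin{lma}
\label{lma:sign}
For every $c\in A_\sa$ and every color $i$, there is a self-adjoint $\sigma\in A_\omega$ that commutes with $c$ and satisfies $\sigma^2=k_i^2$ and $c\sigma\geq0$.
\end{lma}
\begin{proof}
Lift $\psi(c)$ and $d$ to commuting self-adjoint sequences $(x_m)$ and $(d_m)$. Let $s_m$ be the sign of $x_m$, with value $1$ on the kernel. The resulting symmetry $s\in F$ commutes with $d$ and $\psi(c)$, and $\psi(c)s\geq0$. Set $\sigma:=\varphi(ds)$. Then $\sigma^2=k^2$, and $c\sigma=\varphi(\psi(c)s)\geq0$ by \eqref{eq:module}. In particular, $c\sigma$ is self-adjoint, so $c$ and $\sigma$ commute.
\end{proof}

\begin{thm}
\label{thm:rr}
Every \ca{} $A$ satisfies $\rr(A)\leq\dimnuc(A)$.
\end{thm}
\begin{proof}
Assume that $\dimnuc(A)=n<\infty$. By \cite[Proposition~2.6, Remark~2.11]{WZ10}, we may assume that $A$ is unital and separable. Given $c_0,\ldots,c_n\in A_\sa$ and $\varepsilon>0$, apply Lemma~\ref{lma:sign} to $c_i$ and the color $i$ to obtain $\sigma_i$. Then
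\[
\sum_{i=0}^n(c_i+\varepsilon\sigma_i)^2\geq\varepsilon^2\sum_{i=0}^nk_i^2\geq\frac{\varepsilon^2}{n+1},
\]
by operator convexity of the square. Passing to representing sequences, we find self-adjoint elements of $A$ within $\varepsilon$ of the $c_i$ whose squares have invertible sum.
\end{proof}

\begin{pgr}
\label{pgr:cut}
Fix a color, an element $a\in A_\sa$ and $\delta\in(0,1)$. Set $x:=\max\{d,\delta/4\}^{-1}\psi(a)$, and lift $x$ and $d$ to commuting self-adjoint sequences $(x_m)$ and $(d_m)$ with $0\leq d_m\leq1$. An expression such as $[d\geq\delta,\,x\in C]$ denotes the projection in $F$ represented by the corresponding joint spectral projections of $d_m$ and $x_m$. We use the subscript $m$ for these representatives.

Set $D:=[d\geq\delta/2]$. Then \eqref{eq:module2} applies to all $y\in DF$. We have $\rho(a)D=xD=Dx$, and $\rho(A)$ commutes with $d$. It follows that
\begin{equation}
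\label{eq:cut}
\rho(f(a))D=f(x)D,\qquad \rho(c)[d\geq\delta]=D\rho(c)[d\geq\delta],\qquad\|\psi(c)[d<\delta]\|\leq\delta\|c\|
\end{equation}
for continuous functions $f$ and $c\in A$.
\end{pgr}

We will discard summands of $F_m$ that contain too few minimal projections. This is justified by the following lemma.

\begin{lma}
\label{lma:small}
Fix a color. Let $e\in A_+$, let $z\in I_l(e)$ be a contraction, and let $r\in F$ be a central projection. Let $q=(q_m)\in F$ be a projection such that $q_m$ has rank at most $l$ in every simple summand of $F_m$. If $(d-\delta)_+r\rho(e)\in qFq$, then $\|r\psi(z)\|\leq\delta$.
\end{lma}
\begin{proof}
Consider the order zero map $\chi\colon A\to F$ given by $\chi(c):=(d-\delta)_+r\rho(c)$. The irreducible representations of $qFq$ have dimension at most $l$. Hence, if $\sigma$ is an irreducible representation of $F$, then $\sigma(\chi(e))$ has rank at most $l$. The supporting homomorphism of $\sigma\chi$ is therefore a representation of $A$ in which $e$ has rank at most $l$, and so it annihilates $z$. Thus $\chi(z)=0$, and $\|r\psi(z)-\chi(z)\|\leq\delta$.
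\end{proof}

\section{Labelling and isolating cells}

A \emph{frame} is a c.p.c.\ order zero map from a finite-dimensional algebra with fixed matrix units $(e_{st})$ into $A$. We call the indices $s$ \emph{cells}, and we call the set of cells of one simple summand a \emph{block}. In this section $\varphi$ is a frame, $h=\varphi(1)$, $\pi$ is the supporting homomorphism, and $\delta\in(0,1)$. We set
\[
P:=1_{[\delta/2,1]}(h),\qquad E_s:=1_{[\delta,1]}(h)\pi(e_{ss}).
\]

\begin{lma}
\label{lma:flatten}
Let $a\in A_\sa$, and let $x$ be a self-adjoint element in the domain of $\varphi$. Set $R:=a-\pi(x)$ and $G:=\min\{2h/\delta,1\}$. Then $a_1:=a-GR-RG+GRG$ belongs to $A_\sa$, and
\[
a_1P=\pi(x)P,\qquad\|a_1-a\|\leq\tfrac4\delta\|a\varphi(1)-\varphi(x)\|.
\]
\end{lma}
\begin{proof}
We have $RG\in A$ and $\|RG\|\leq\frac2\delta\|Rh\|$, and $a_1-a=-GR-(1-G)RG$. Moreover, $a_1=\pi(x)+(1-G)R(1-G)$ and $(1-G)P=0$.
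\end{proof}

If $x$ is diagonal, then $a_1$ labels the cells by the entries of $x$. The next result deals with occurrences of these labels outside the frame.

\begin{lma}
\label{lma:isolate}
Let $x=\sum_s\lambda_se_{ss}$ with distinct real numbers $\lambda_s$, and let $a\in A_\sa$ satisfy $aP=\pi(x)P$. Let $Q$ be a set of cells that meets each block in either zero or at least $n+1$ cells. For all $s,t\in Q$ in the same block, let $v_{st}\in A$ satisfy $v_{st}E_t=\pi(e_{st})E_t$.

Then for all sufficiently small $\mu>0$ there is a self-adjoint $\Delta\in A_\omega$ with $\|\Delta\|\leq\mu$ such that:
\begin{enumerate}
\item $\Delta$ commutes with $a$ and is supported under the spectral projection of $a$ for $\bigcup_{s\in Q}[\lambda_s,\lambda_s+2\mu]$;
\item in every unital representation of $A_\omega$, a projection that commutes with $a+\Delta$ and all $v_{st}$ also commutes with $E_s$ for every $s\in Q$.
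\end{enumerate}
\end{lma}
\begin{proof}
Assume that $6\mu<|\lambda_s-\lambda_t|$ for $s\neq t$. Let $g$ be $0$ on $[0,\delta/2]$, linear on $[\delta/2,\delta]$, and $1$ on $[\delta,1]$. Set $G:=g(h)\sum_{s\in Q}\pi(e_{ss})\in A$. Then $aG=\pi(x)G=Ga$, and the spectral projection of $G$ for $\{1\}$ is $\sum_{s\in Q}E_s$.

Assign a color $i(t)$ to each $t\in Q$, in such a way that all colors occur in each block that meets $Q$. Set $\nu_t:=\lambda_t+\mu$. Let $\sigma_t$ be given by Lemma~\ref{lma:sign} for the element $a-\nu_t$ and the color $i(t)$. Choose a continuous $u_t\colon\RR\to[0,1]$ that is $1$ within distance $\mu/4$ of $\nu_t$ and vanishes at distance $\mu/2$ and beyond. Set
\[
\theta_t:=u_t(a)\sigma_t,\qquad \Delta:=\mu G+\frac\mu4\sum_{t\in Q}\theta_t.
\]
Since $u_t$ vanishes at all $\lambda_s$, the self-adjoint contractions $G$ and $\theta_t$ are pairwise orthogonal. They all commute with $a$. This gives $\|\Delta\|\leq\mu$ and (1). Now fix a representation of $A_\omega$ on $H$.

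\emph{Claim: If $t\in Q$ and $(a+\Delta)\zeta=\nu_t\zeta$, then $k_{i(t)}\zeta\in E_tH$.}
Let $\chi$ be a character of the commutative algebra generated by $1$, $a$, $G$ and the $\theta_s$, such that $\chi(a+\Delta)=\nu_t$.

If $\chi(G)>0$, then $\chi(a)=\lambda_s$ for some $s$, and $\chi$ vanishes on all the $\theta$'s. From $\lambda_s+\mu\chi(G)=\lambda_t+\mu$ we get $\chi(a)=\lambda_t$ and $\chi(G)=1$.

If $\chi(G)=0$, then $|\chi(a)-\nu_t|\leq\mu/4$, and so $\chi(\theta_s)=0$ for $s\neq t$. The numbers $\chi(a-\nu_t)$ and $\frac\mu4\chi(\theta_t)$ have sum zero and nonnegative product, so both vanish.

By the spectral theorem, $\zeta=\zeta_1+\zeta_2$, where
\[
a\zeta_1=\lambda_t\zeta_1,\quad G\zeta_1=\zeta_1,\qquad a\zeta_2=\nu_t\zeta_2,\quad\theta_t\zeta_2=0.
\]
Thus $\sigma_t\zeta_2=0$, and hence $k_{i(t)}\zeta_2=0$. The first two equations characterize the space $E_tH$, which is invariant under $k_{i(t)}$ because this element commutes with $A$. This proves the claim.

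Let $T$ be a projection as in (2), let $s\in Q$, and let $\xi\in E_sH$. Given a color $i$, choose $t\in Q$ in the block of $s$ with $i(t)=i$. The vector $\xi_t:=\pi(e_{ts})\xi$ lies in $E_tH$, so it is an eigenvector of $a+\Delta$ for $\nu_t$. The same then holds for $T\xi_t$. Using the claim and $\xi=v_{st}\xi_t$, we obtain
\[
k_iT\xi=v_{st}k_iT\xi_t\in v_{st}E_tH= E_sH.
\]
Summing over $i$ gives $T\xi\in E_sH$. Since $T$ is self-adjoint, it commutes with $E_s$.
\end{proof}

\section{Generating on one color}

From now on we assume that $n\geq1$. In this section we handle one color by perturbing a label $a$ and a link $\beta$. We keep track of the supports of the perturbations, so that different colors can later share the same coordinates.

\begin{pgr}
\label{pgr:graded}
Let $a\in A_\sa$, let $C_+,C_-\subseteq\RR$ be compact, and let $\tau>0$. Write $C_\pm^j$ for the closed $j\tau$-neighborhood of $C_\pm$, and set $C^j:=C_+^j\cup C_-^j$. We assume that $C_+^5$ and $C_-^5$ are disjoint. Let $P_\pm$ be the spectral projection of $a$ for $C_\pm^4$. We call $y\in A_\omega$ \emph{even} if $y=P_+yP_++P_-yP_-$, and \emph{odd} if $y=P_+yP_-+P_-yP_+$.
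\end{pgr}

\begin{lma}
\label{lma:color}
In this setting, fix a color $i$ and $\delta\in(0,1)$. Let $\beta\in A_\sa$ satisfy $P_+\beta P_+=P_-\beta P_-=0$. Let $z\in A$ be a self-adjoint contraction supported under the spectral projection of $a$ for $C_+$. Assume that $z\in I_n(f(a))$ for a continuous function $f\geq0$ supported in $C_-$.

Then there are sequences of even self-adjoint elements $\Delta_m\in A_\omega$, odd self-adjoint elements $\Gamma_m\in A$, and positive contractions $\kappa_m\in A$ such that:
\begin{enumerate}
\item $\|\Delta_m\|\to0$ and $\|\Gamma_m\|\to0$;
\item the element $\kappa:=(\kappa_m)\in A_\omega$ satisfies $0\leq\kappa\leq k_i$ and $\|z(k_i-\kappa)\|\leq\delta$;
\item for $\omega$-almost all $m$, every reducing projection $T$ for $\{a+\Delta_m,\beta+\Gamma_m\}$ satisfies $\|[T,z]\kappa_m\|\leq4\delta$.
\end{enumerate}
\end{lma}
\begin{proof}
Choose continuous functions $f_+,w,u_+,u_-\colon\RR\to[0,1]$ as follows:
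\begin{itemize}
\item $f_+$ is $1$ on $C_+$ and supported in $C_+^1$;
\item $w$ is $1$ on $C^2$ and supported in $C^3$;
\item $u_\pm$ is $1$ on $C_\pm^3$ and supported in $C_\pm^4$.
\end{itemize}

\emph{Step 1: Choosing the cells.}
In the notation of Paragraph~\ref{pgr:cut}, set
\[
p^\pm:=[d\geq\delta/2,\,x\in C_\pm^3],\quad
o:=[d\geq\delta/2,\,x\in C_+^1],\quad
\tilde q^\pm:=[d\geq\delta,\,x\in C_\pm^1].
\]
Let $r_m$ be the sum of the units of those simple summands of $F_m$ in which $\tilde q_m^+$ is nonzero and $\tilde q_m^-$ has rank at least $n+1$. Set $q^\pm:=r\tilde q^\pm$, $q:=q^++q^-$ and $p:=p^++p^-$.

Since $z=zf_+(a)$, it follows from \eqref{eq:cut} that $\psi(z)[d\geq\delta]=\psi(z)\tilde q^+$. Hence $\|\psi(z)(1-\tilde q^+)\|\leq\delta$. Let $r'$ be the central projection given by the summands in which $\tilde q_m^-$ has rank at most $n$. The element $(d-\delta)_+r'\rho(f(a))=(d-\delta)_+r'f(x)$ lies in the corner of $r'\tilde q^-$, and so $\|r'\psi(z)\|\leq\delta$ by Lemma~\ref{lma:small}. Considering the central projections $r$, $r'$ and $1-r-r'$ separately, we get $\|\psi(z)(1-q)\|\leq\delta$. By \eqref{eq:module}, the element $\kappa:=\varphi(dq)$ satisfies (2).

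Set $y:=p\rho(\beta)p$ and $\zeta:=\rho(z)q$, which belong to $F$. We have $u_\pm(a)\beta u_\pm(a)=0$ and $z=f_+(a)zf_+(a)$. Therefore \eqref{eq:cut} gives $p^\pm yp^\pm=0$ and $\zeta=o\zeta q^+$. It also gives $\rho(w(a)\beta)q=w(x)yq$. Using \eqref{eq:module2}, we obtain
\begin{equation}
\label{eq:relations}
\begin{gathered}
a\varphi(p)=\varphi(xp),\qquad u_\pm(a)\varphi(p^\pm)=\varphi(p^\pm),\\
w(a)\big(\beta\varphi(q)-\varphi(yq)\big)=0,\qquad z\varphi(q)=\varphi(\zeta).
\end{gathered}
\end{equation}

\emph{Step 2: Passing to frames.}
Lift $y$ to a bounded sequence of self-adjoint $y_m\in p_mF_mp_m$ with $p_m^\pm y_mp_m^\pm=0$, and lift $\zeta$ to a bounded sequence $\zeta_m\in o_mF_mq_m^+$. Restrict $\varphi_m$ to $p_mF_mp_m$. By Lemma~\ref{lma:move}, after changing these maps by amounts tending to $0$, we may assume that $\varphi_m(p_m^\pm)$ is supported under $P_\pm$. Set $\kappa_m:=\varphi_m(d_mq_m)$.

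Choose matrix units of $p_mF_mp_m$ for which $x_mp_m$ and $d_mp_m$ are diagonal. Each cell has a sign, according to whether it lies under $p_m^+$ or $p_m^-$. Let $O$ and $Q$ be the sets of cells under $o_m$ and $q_m$. Perturbing by amounts tending to $0$, we arrange that $x_mp_m=\sum_s\lambda_se_{ss}$ has distinct entries, and that $y_m$ has a nonzero entry $y_{st}$ whenever $s,t$ lie in one block and have opposite signs. For $s\in O\cup Q$, the label $\lambda_s$ then lies in the interior of $C_+^2$ or $C_-^2$, according to the sign of $s$.

The relations \eqref{eq:relations} hold at stage $m$ up to errors that tend to $0$. We now work at stage $m$, drop this index, and use the notation of the previous section. Set $E:=\sum_{s\in Q}E_s$.

\emph{Step 3: Making labels and links exact.}
Lemma~\ref{lma:flatten} gives $a_1\in A_\sa$ with $a_1P=\pi(xp)P$ and $\|a_1-a\|\to0$. Its formula shows that $a_1-a$ is even. Thus $a_1$ commutes with $P_\pm$ and agrees with $a$ on $1-P_+-P_-$. Once $\|a_1-a\|<\tau$, the spectral projection of $a_1$ for $C_\pm^3$ therefore lies under $P_\pm$. In particular, $W:=w(a_1)$ is even.

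Let $G:=g(h)\pi(q)$ be as in the proof of Lemma~\ref{lma:isolate}. Then $G$ is even, $WG=G$, and $GE=E$. Set
\[
R:=\beta-\pi(y),\qquad\Gamma:=-WRG-GRW+GRG\in A_\sa.
\]
Since $P_\pm RP_\pm=0$, the element $\Gamma$ is odd. We have
\[
\|WRG\|\leq\tfrac1\delta\|w(a)(\beta\varphi(q)-\varphi(yq))\|+\|w(a_1)-w(a)\|\|R\|\to0,
\]
and $GRG=G(WRG)$. Hence $\|\Gamma\|\to0$. Moreover, $(\beta+\Gamma)E=\beta E-WRE$.

For $s\in O\cup Q$, choose a continuous function $f_s$, supported in $C^2$, that is $1$ near $\lambda_s$ and $0$ near all other labels. Since $f_sw=f_s$, we get
\[
f_s(a_1)(\beta+\Gamma)E=f_s(a_1)\pi(y)E=\pi(e_{ss}y)E.
\]
Let $s\in O\cup Q$ and $t\in Q$ lie in the same block. If their signs differ, set
\[
v_{st}:=y_{st}^{-1}f_s(a_1)(\beta+\Gamma)f_t(a_1).
\]
If their signs agree, choose a cell $t'\in Q$ of the opposite sign in this block, and set $v_{st}:=v_{st'}v_{t't}$. In both cases $v_{st}\in A$ and
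\begin{equation}
\label{eq:links}
v_{st}E=\pi(e_{st})E.
\end{equation}

\emph{Step 4: Isolation.}
Apply Lemma~\ref{lma:isolate} to $a_1$ and $Q$, with $\mu<1/m$, to obtain $\Delta'\in A_\omega$. If $\mu$ is small enough, then part (1) of that lemma shows that $\Delta'$ is even and that $f_s(a_1+\Delta')=f_s(a_1)$ for all $s\in O\cup Q$. Set $\Delta:=a_1-a+\Delta'$. Then $\Delta$ is even, its norm tends to $0$, and all $v_{st}$ belong to $C^*(1,a+\Delta,\beta+\Gamma)$.

Let $T$ be a reducing projection for $\{a+\Delta,\beta+\Gamma\}$. By Lemma~\ref{lma:isolate}, it commutes with $E$. It also commutes with $v:=\sum\zeta_{st}v_{st}$, where $\zeta_{st}$ are the entries of $\zeta$. By \eqref{eq:links} we have $vE=\pi(\zeta)E$, and so
\[
\|(z-v)E\|\leq\tfrac1\delta\|z\varphi(q)-\varphi(\zeta)\|\leq\delta
\]
for $\omega$-almost all $m$. Hence $\|[T,z]E\|=\|[T,(z-v)E]\|\leq2\delta$. Since $\|(1-E)\kappa_m\|\leq\delta$, this proves (3). For the remaining indices $m$ we take $\Delta_m=\Gamma_m=0$.
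\end{proof}

\section{Establishing the bound for the generator rank}

In this section we combine the colors and prove the main result, Theorem~\ref{thm:main}.

Let $\mathcal{G}$ be the countable set of compactly supported, piecewise linear functions $\RR\to[0,1]$ whose breakpoints, and values at the breakpoints, are rational. For $c\in A_\sa$, let $J_c$ be the closed span of all products
\begin{equation}
\label{eq:product}
x_0g_1(c)x_1g_2(c)\cdots g_{2n+4}(c)x_{2n+4},
\end{equation}
where $x_l\in A$ and the functions $g_l\in\mathcal{G}$ have pairwise disjoint supports. This is an ideal. An irreducible representation is nonzero on $J_c$ exactly when the image of $c$ has at least $2n+4$ points in its spectrum.

\begin{lma}
\label{lma:split}
A generic tuple $(a_0,\ldots,a_n)\in A_\sa^{n+1}$ satisfies
\[
I_{2n+3}(1)\subseteq J_{a_0}+\cdots+J_{a_n}.
\]
\end{lma}
\begin{proof}
Let $z\in I_{2n+3}(1)$ be a contraction and let $\delta\in(0,1)$. The set of tuples with $\dist(z,\sum_iJ_{a_i})<(2n+3)\delta$ is open, since the products \eqref{eq:product} depend continuously on $c$. By Baire's theorem, it suffices to show that it is dense.

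For each color $i$, apply Paragraph~\ref{pgr:cut} to $a_i$. Let $q_i$ be the part of $[d\geq\delta]$ that lies in the summands where this projection has rank at least $2n+4$. By \eqref{eq:cut} and Lemma~\ref{lma:small} with $e=1$, we have $\|\psi_i(z)(1-q_i)\|\leq\delta$. Hence, for $\omega$-almost all $m$,
\[
\Big\|z-\sum_iz\varphi_{i,m}(d_{i,m}q_{i,m})\Big\|<(n+2)\delta.
\]
Fix $i$ and consider the frame obtained by restricting $\varphi_{i,m}$ to the corner of $q_{i,m}$. Perturb $x_mq_{i,m}$ slightly so that its eigenvalues are distinct. By \eqref{eq:module2} and Lemma~\ref{lma:flatten}, there are $a_i'\in A_\sa$ with $\|a_i'-a_i\|\to0$ that act on $P$ as this diagonal matrix.

If an irreducible representation of $A$ is nonzero on $(h-\delta)_+$, then all labels of some block are eigenvalues of $a_i'$ in it. Thus $(h-\delta)_+\in J_{a_i'}$, and $\varphi_{i,m}(d_{i,m}q_{i,m})$ has distance at most $\delta$ from $J_{a_i'}$. The tuple $(a_0',\ldots,a_n')$ is as required.
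\end{proof}

\begin{prp}
\label{prp:corner}
Let $f,g_1,\ldots,g_{2n+2}\in\mathcal{G}$ have pairwise disjoint supports, and let $x_0,\ldots,x_{2n+2}\in A$. For $c\in A_\sa$, set
\[
z(c):=f(c)x_0g_1(c)x_1\cdots g_{2n+2}(c)x_{2n+2}f(c).
\]
Then a generic tuple $(c,b_1,\ldots,b_n)\in A_\sa^{n+1}$ satisfies $z(c)\in C^*(1,c,b_1,\ldots,b_n)$.
\end{prp}
\begin{proof}
Replacing $x_0$ by $ix_0$ interchanges real and imaginary parts, up to sign, so it suffices to treat the real part of $z(c)$. We may assume that the $x_l$ are contractions. Fix a tuple $(c,b_1,\ldots,b_n)$, let $z$ be the real part of $z(c)$, and let $\delta\in(0,1)$. We find tuples $(c',b_1',\ldots,b_n')$ in $A_\omega$, arbitrarily close to the given one, such that
\begin{equation}
\label{eq:goal}
\dist\big(z,C^*(1,c',b_1',\ldots,b_n')\big)\leq30(n+1)\delta.
\end{equation}
Choosing an approximating polynomial and passing to representing sequences gives such tuples in $A$, with a slightly larger constant. Since $z(c)$ is continuous in $c$, the result then follows from Baire's theorem.

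Let $Y_1$ be the support of $f$, let $Y_2$ be the union of the supports of $g_1,\ldots,g_{n+1}$, and let $Y_3$ be the union of the supports of the remaining $g_l$. Choose continuous functions $h_1,h_2,h_3\colon\RR\to[0,1]$ with pairwise disjoint compact supports such that $h_l$ is $1$ on a neighborhood of $Y_l$. Set $e_l:=h_l(c)$. Choose also $\tilde e_l\in C^*(1,c)$ with $e_l\tilde e_l=e_l$ and $e_{l'}\tilde e_l=0$ for $l'\neq l$.

\emph{The color $0$.}
We apply Lemma~\ref{lma:color} with
\[
a^{(0)}:=c,\qquad\beta^{(0)}:=e_1b_1e_3+e_3b_1e_1,\qquad C_+:=Y_1,\qquad C_-:=Y_3,
\]
and with $z^{(0)}:=z$. We take $\tau$ so small that $h_1=1$ on $C_+^5$ and $h_3=1$ on $C_-^5$. By Paragraph~\ref{pgr:ideals}, we have $z\in I_n(\sum_{l>n+1}g_l(c))$, so the hypotheses are satisfied. We obtain $\Delta_m^{(0)}$, $\Gamma_m^{(0)}$ and $\kappa_m^{(0)}$.

Set $c':=c+\Delta_m^{(0)}$. This perturbation is even. When its norm is less than $\tau$, it only moves spectrum inside sets on which all $h_l$ are constant. Hence $h_l(c')=e_l$ for $l=1,2,3$. Since $\Gamma_m^{(0)}$ is odd, we have
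\begin{equation}
\label{eq:gamma0}
e_1\Gamma_m^{(0)}e_3+e_3\Gamma_m^{(0)}e_1=\Gamma_m^{(0)},\qquad e_l\Gamma_m^{(0)}e_{l'}=0\quad\text{for }l,l'\in\{1,2\}.
\end{equation}

\emph{The colors $j=1,\ldots,n$.}
Choose $M>\|b_j\|+1$, and set $\ell_l:=e_l(b_j+M)e_l$ for $l=1,2$. Then $\ell_l$ is positive and generates the same hereditary subalgebra as $e_l$. Set
\[
a^{(j)}:=\ell_1-\ell_2,\qquad\beta^{(j)}:=e_1b_je_2+e_2b_je_1.
\]
We have $z\in\overline{\ell_1A\ell_1}\cap I_n(\ell_2)$. By Paragraph~\ref{pgr:ideals}, for small $\tau>0$ there is a self-adjoint contraction $z^{(j)}\in I_n((\ell_2-6\tau)_+)$ with $\|z^{(j)}-z\|<\delta$ that is supported under the spectral projection of $\ell_1$ for $[6\tau,\infty)$. Apply Lemma~\ref{lma:color} to $a^{(j)}$, $\beta^{(j)}$ and $z^{(j)}$, with $C_+:=[6\tau,\|a^{(j)}\|+7\tau]$ and $C_-:=-C_+$. We obtain $\Delta_m^{(j)}$, $\Gamma_m^{(j)}$ and $\kappa_m^{(j)}$.

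We realize these perturbations by changing $b_j$. Let $\gamma$ be a continuous function that vanishes near $0$ and satisfies $\gamma(\lambda)=1/\lambda$ for $\lambda\geq2\tau$. Set
\[
Z:=\sum_{l=1}^2\tilde e_l(b_j+M)e_l\gamma(\ell_l).
\]
Then $e_3Z=0$, and $e_lZ=\ell_l\gamma(\ell_l)$ for $l=1,2$. Thus $e_1Z$ acts as $1$ on $P_+$ and as $0$ on $P_-$, while $e_2Z$ does the opposite. Here $P_\pm$ are the projections belonging to the color $j$. In particular, $\Delta^\pm:=P_\pm\Delta_m^{(j)}P_\pm$ belongs to $A_\omega$. Set
\[
b_j':=b_j+Z\big(\Delta^+-\Delta^-+\Gamma_m^{(j)}\big)Z^*,
\]
and for $j=1$ add the further summand $\Gamma_m^{(0)}$. Using \eqref{eq:gamma0}, we obtain
\begin{align*}
e_1(b_j'+M)e_1-e_2(b_j'+M)e_2&=a^{(j)}+\Delta_m^{(j)},\\
e_1b_j'e_2+e_2b_j'e_1&=\beta^{(j)}+\Gamma_m^{(j)},\\
e_1b_1'e_3+e_3b_1'e_1&=\beta^{(0)}+\Gamma_m^{(0)}.
\end{align*}
Since $Z$ does not depend on $m$, the tuple $(c',b_1',\ldots,b_n')$ converges to the given tuple as $m\to\omega$.

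\emph{Combining the colors.}
Set $K:=\sum_{i=0}^n\kappa_m^{(i)}$. By Lemma~\ref{lma:color}(2) and $\sum_ik_i=1$, for $\omega$-almost all $m$ we have
\[
\|1-K\|\leq2,\qquad\|z(1-K)\|\leq3(n+1)\delta.
\]
Let $T$ be a reducing projection for $\{c',b_1',\ldots,b_n'\}$, and set $\Xi:=[T,z]$. Since $e_l=h_l(c')$, the projection $T$ commutes with $a^{(i)}+\Delta_m^{(i)}$ and $\beta^{(i)}+\Gamma_m^{(i)}$ for every color $i$. By Lemma~\ref{lma:color}(3), we get $\|\Xi\kappa_m^{(i)}\|\leq6\delta$. As $\Xi^*=-\Xi$, it follows that $\|K\Xi\|=\|\Xi K\|\leq6(n+1)\delta$. Moreover,
\[
\|(1-K)\Xi(1-K)\|\leq2\|1-K\|\|z(1-K)\|\leq12(n+1)\delta.
\]
From $\Xi=\Xi K+K\Xi(1-K)+(1-K)\Xi(1-K)$ we conclude that $\|\Xi\|\leq30(n+1)\delta$. Now \eqref{eq:goal} follows from Lemma~\ref{lma:distance}.
\end{proof}

\begin{thm}
\label{thm:main}
Let $A$ be a separable \ca, let $n\geq1$ satisfy $\dimnuc(A)\leq n$, and let $X$ be the space of characters of $\widetilde{A}$. Then
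\[
\dim(X\times X)\leq\gr(A)\leq\max\{n,\dim(X\times X)\}\leq2n.
\]
In particular, a generic self-adjoint $(2n+1)$-tuple generates $A$. If $A$ has no characters, then a generic self-adjoint $(n+1)$-tuple generates $A$.
\end{thm}
\begin{proof}
The last two statements follow from the inequalities and Theorem~\ref{thm:basic}. For the inequalities, we may assume that $A$ is unital, by \cite[Remark~2.11]{WZ10}. Since $C(X)$ is a quotient of $A$, the first inequality follows from Theorems~\ref{thm:basic} and~\ref{thm:subhom}. Nuclear dimension does not increase in ideals and quotients, and it equals the dimension of the spectrum for separable homogeneous algebras \cite[Propositions~2.3, 2.5, Corollary~2.10]{WZ10}. Hence the spaces $X_d$ of $d$-dimensional irreducible representations of $A$ have dimension at most $n$. In particular $\dim(X\times X)\leq2n$.

Set $N:=\max\{n,\dim(X\times X)\}$ and $I:=I_{2n+3}(1)$. Since $\lceil(n+1)/2\rceil\leq n$, Theorem~\ref{thm:subhom} gives $\gr(A/I)\leq N$. We claim that a generic tuple $a=(a_0,\ldots,a_N)\in A_\sa^{N+1}$ has the following properties, where $B:=C^*(1,a_0,\ldots,a_N)$:
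\begin{enumerate}
\item the image of $a$ generates $A/I$;
\item $\sum_ja_j^2$ is invertible;
\item $I\subseteq J_{a_0}+\cdots+J_{a_n}$;
\item $z(a_j)\in B$ for $j=0,\ldots,n$ and all functions $z(\cdot)$ as in Proposition~\ref{prp:corner}.
\end{enumerate}
Property (1) is generic because the quotient map is open. For (2) and (3) we use Theorem~\ref{thm:rr} and Lemma~\ref{lma:split}. For (4), apply Proposition~\ref{prp:corner} to the first $n+1$ coordinates, with $a_j$ in the role of $c$. By continuity it suffices to take the $x_l$ from a countable dense set, so (4) amounts to countably many generic conditions.

Let $a$ be such a tuple, let $c=a_j$ with $j\leq n$, and let $y$ be a product as in \eqref{eq:product}. Choose finitely many $f_\alpha\in\mathcal{G}$ whose sum is $1$ on the spectrum of $c$ and whose supports have small diameter. For any two indices $\alpha,\alpha'$ there is then $f\in\mathcal{G}$ with $ff_\alpha=f_\alpha$ and $ff_{\alpha'}=f_{\alpha'}$ whose support meets the supports of at most two of the $g_l$. Absorbing two of the factors $g_l(c)$ into the coefficients, we see that $f_\alpha(c)yf_{\alpha'}(c)$ has the form $z(c)$. It therefore lies in $B$, and summing over $\alpha,\alpha'$ gives $y\in B$.

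Thus $J_{a_j}\subseteq B$ for $j=0,\ldots,n$. By (3) we get $I\subseteq B$, and then $B=A$ by (1). By (2), the unit belongs to $C^*(a_0,\ldots,a_N)$. Hence $a$ generates $A$.
\end{proof}

\begin{cor}
\label{cor:one}
Let $A$ be a separable \ca{} of nuclear dimension at most one. Then the following are equivalent:
\begin{enumerate}
\item The generators of $A$ are dense in $A$.
\item The generator rank of $A$ is at most one.
\item The space of characters of $A$ is totally disconnected.
\end{enumerate}
If they fail, then $\gr(A)=2$.
\end{cor}
\begin{proof}
We have $\rr(A)\leq1$ by Theorem~\ref{thm:rr}, so (1) and (2) are equivalent by Theorem~\ref{thm:basic}. Let $X$ be as in Theorem~\ref{thm:main}. Condition (3) holds exactly when $\dim(X)\leq0$, in which case $\gr(A)\leq1$. Otherwise $X$ contains a nondegenerate continuum, so $\dim(X\times X)\geq2$ and $\gr(A)=2$.
\end{proof}

Pairing self-adjoint generators as real and imaginary parts, we also obtain:

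\begin{cor}
\label{cor:finite}
Every separable \ca{} of nuclear dimension at most $n$ is generated by $n+1$ elements. If it has no characters, then $\lfloor n/2\rfloor+1$ elements suffice.
\end{cor}

For $n=0$, this follows from Corollary~\ref{cor:one}, since the space of characters then has dimension at most zero.

\begin{rmks}
(1) The bound $2n$ in Theorem~\ref{thm:main} is attained by $C([0,1]^n)$. It is optimal even for the mere existence of generators, since the van Kampen--Flores complexes have dimension $n$ and do not embed in $\RR^{2n}$. The same examples show that $n+1$ is optimal in Corollary~\ref{cor:finite}.

(2) Unital, separable, simple, nuclear, $\mathcal{Z}$-stable algebras have nuclear dimension at most one \cite{CETWW21}, and so do separable, nuclear, $\mathcal{O}_\infty$-stable algebras \cite{BGSW22}. Corollary~\ref{cor:one} therefore recovers \cite[Corollaries~5.6, 5.7]{Thi22}. It applies equally to algebras with elementary subquotients. For example, the Cuntz--Toeplitz algebras $\mathcal{T}_k$ with $k\geq2$ have nuclear dimension one \cite{Eas20} and no characters, so they have generator rank one. The Toeplitz algebra has nuclear dimension one \cite{BW19} and a circle of characters, so it has generator rank two.

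(3) Theorem~\ref{thm:rr} does not require separability. Together with \cite[Theorem~8.5]{WZ10}, it shows that the real rank of the uniform Roe algebra of a discrete metric space of bounded geometry is at most the asymptotic dimension of the space.

(4) Theorem~\ref{thm:main} determines the generator rank whenever $\dim(X\times X)\geq n$. In the other cases with $n\geq2$ it gives only bounds, and it says nothing about the nonnuclear algebras treated in \cite{Thi22}. Our proof spends one coordinate on each color, whereas Theorem~\ref{thm:subhom} suggests that large irreducible representations should leave much more room.
\end{rmks}

\begin{qst}
Let $A$ be a separable \ca{} of finite nuclear dimension without finite-dimensional irreducible representations. Is a generic element of $A$ a generator?
\end{qst}

\end{document}
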